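\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{PROP}[TEO]{Proposition}
\newtheorem{LEM}[TEO]{Lemma}
\theoremstyle{definition}
\newtheorem{DEF}[TEO]{Definition}
\newtheorem{REMS}[TEO]{Remarks}

\newcommand\Oh{\mathcal O}
\newcommand\sI{\mathcal I}
\newcommand\sJ{\mathcal J}
\newcommand\fc{\mathfrak c}
\newcommand\fm{\mathfrak m}
\newcommand\proj{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\Ah{\widehat A}
\newcommand\wb{\overline w}
\newcommand\Sb{\overline S}
\newcommand\Wt{\widetilde W}
\newcommand\tb{\overline\theta}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\cost{cost}
\DeclareMathOperator\length{length}

\title{Adjoint and pluricanonical embeddings of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the strong form of Fujita's very ampleness conjecture for smooth complex threefolds polarised by an ample divisor $L$ with $L-K_X$ nef. In particular, $5K_X$ is very ample on every smooth threefold with ample canonical class, and this bound is optimal.
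\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective threefold with canonical divisor $K=K_X$, and $L$ an ample divisor on $X$. Fujita conjectured that $K+mL$ is very ample for $m\ge5$, and also for $m=4$ unless $L^3=1$ (see \cite{F4}, Conjecture~B). We prove this when $L$ is at least as positive as $K$.

\begin{TEO}[Adjoint embeddings]\label{th:main}
Assume that $L-K$ is nef. Then $K+mL$ is very ample if either
\begin{enumerate}
\item $m\ge5$, or
\item $m=4$ and $L^3\ge2$.
\end{enumerate}
\end{TEO}

For surfaces, the conjecture follows from Reider's theorem \cite{Re}. The freeness of $K+4L$ on a threefold is due to Ein and Lazarsfeld \cite{EL}; for the freeness conjecture in every dimension, see the recent preprint \cite{Op}. Much less is known about embeddings. Fujita \cite{F4} showed that $K+6L$ separates distinct points, leaving tangent vectors open. Bayer, Bertram, Macr\`\i\ and Toda \cite{BBMT} derived the very ampleness of $K+6L$ from a conjectural Bogomolov--Gieseker inequality, which is now known to fail on some threefolds \cite{Sch}.

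The proof of Theorem~\ref{th:main} has three ingredients. Suppose that a subscheme $Z$ of length 2 is not separated by $|K+mL|$.
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item As in \cite{F4}, we take a Fujita approximation $P$ of $mL-3E$ on the blowup of $Z$. By the orthogonality theorem of \cite{BDPP}, we can treat $P$ as a surface and apply the index theorem to it, in the manner of Sakai's approach \cite{Sa} to Reider's theorem. This bounds the base locus (\S\ref{sec:base}).
\item The curve embedding theorem of Catanese, Franciosi, Hulek and Reid \cite{CFHR} extracts from the multiplier subscheme a generically Gorenstein curve $B\supset Z$ with $(K+mL)B\le2p_aB$ (\S\ref{sec:red}).
\item Since $L-K$ is nef, adjunction limits how singular a fixed surface can be along $B$ (\S\ref{sec:local}). This forces $LB=1$ (\S\ref{sec:deg}), and then makes $p_aB$ too small (\S\ref{sec:one}).
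\end{enumerate}

The main application is the analogue for smooth threefolds of Bombieri's theorem \cite{Bo}, with the same constant.

\begin{TEO}[Pluricanonical embeddings]\label{th:can}
Let $X$ be a smooth complex projective threefold with $K$ ample. Then $mK$ is very ample for every $m\ge5$.
\end{TEO}

This is the case $L=K$ of Theorem~\ref{th:main}, because $\chi(2K)=\frac12K^3-3\chi(\Oh_X)$ shows that $K^3$ is even. The best earlier bound that we know of is $m\ge10$, due to Lee \cite{Le}. Chen, Chen and Zhang \cite{CCZ} proved that $|5K|$ is birational, also for minimal Gorenstein threefolds of general type.

\begin{REMS}
(1) Both theorems are sharp. A smooth hypersurface $X_{10}\subset\proj(1,1,1,1,5)$ has $K=\Oh(1)$, and $|4K|$ is not birational. A smooth $X_6\subset\proj(1,1,1,2,3)$ with $L=\Oh(1)$ has $L^3=1$ and $K=-2L$, and $K+4L$ is not very ample.

(2) If $-K$ is nef, Theorem~\ref{th:main} applies to every $L$. For example, on a Calabi--Yau threefold $4L$ is very ample whenever $L^3\ge2$. Gallego and Purnaprajna \cite{GP} obtained $8L$ under this assumption, and Oguiso and Peternell \cite{OP} obtained $10L$ without it.

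(3) We do not prove Fujita's conjecture for arbitrary polarised threefolds. The estimate of \S\ref{sec:base} holds in general, but Lemma~\ref{lem:genus} needs $L-K$ nef.
\end{REMS}

\subsection*{Conventions}

Curves such as $B$ and $C$ are purely 1-dimensional schemes, possibly reducible or nonreduced, whereas $W$ is always an integral curve and $S$ a prime divisor. Degrees are taken with respect to $L$. We omit pullbacks from the notation, and write $x_+=\max(x,0)$. For multiplier ideals, including the vanishing and restriction theorems, see \cite{La}, Chap.~9.

A \emph{slice} of $W$ is the germ $(\Sigma,p)$, where $\Sigma$ is a member of a very ample multiple of $L$, general with respect to the finitely many subschemes under discussion, and $p\in\Sigma\cap W$. Multiplier ideals and conductor ideals commute with restriction to a slice.

\subsection*{Notation}

\begin{enumerate}
\item[$t,\nu$] We set $(t,\nu)=(4,2)$ if $L^3\ge2$, and $(t,\nu)=(5,1)$ if $L^3=1$.
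\item[$H$] The divisor $K+mL$, for a fixed integer $m\ge t$. It is free by \cite{EL}.
\item[$Z$] A subscheme of $X$ of length 2.
\item[$s$] The degree $L^2S$ of a surface $S$. Its normalisation is $\Sb$.
\item[$\delta_W(S)$] The $\delta$-invariant of the plane curve germ cut out by $S$ on a slice of $W$. We call $S\supset W$ \emph{singular along $W$} if $\delta_W(S)>0$, and \emph{smooth along $W$} otherwise.
\item[$\Delta(S)$] The sum $\sum_W(LW)\,\delta_W(S)$.
\end{enumerate}

\section{The base locus}\label{sec:base}

Let $X'\to X$ be the blowup of $Z$, with exceptional Cartier divisor $E$. Write $3E=\sum e_jE_j$ with $E_j$ prime, and let $w_j$ be the order of vanishing along $E_j$. There are two possibilities.
\begin{enumerate}
\renewcommand\labelenumi{(\roman{enumi})}
\item $Z=\{x_1,x_2\}$. Then $w_j=\mult_{x_j}$, $e_j=3$ and $E_j^3=1$.
\item $\sI_Z=(x,y,z^2)$ in local coordinates. Then $X'$ is the weighted blowup with weights $(2,2,1)$, $w_1$ is the weighted order, $e_1=6$ and $E_1^3=1/4$.
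\end{enumerate}
Put $w=\sum w_j$. In both cases the birational transform $D'$ of an effective $\Q$-divisor $D$ on $X$ satisfies
\begin{equation}\label{eq:E2}
D'(e_jE_j)^2=-9w_j(D).
\end{equation}

\begin{LEM}\label{lem:w}
Let $D$ be an effective $\Q$-divisor on $X$.
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item If $W$ meets $Z$ then $w(D)\ge\mult_WD$.
\item If $\sJ(D)\subset\sI_Z$ then $w(D)\ge2$. In particular $w(S)\ge2$ if $Z\subset S$.
\item If the local equations of $S$ and their first partial derivatives lie in $\sI_Z$, then $w(S)\ge3$.
\end{enumerate}
\end{LEM}

\begin{proof}
Part (a) and the case of two points are clear. In case (ii), the general smooth germ $\Gamma\colon(x,y)=(az^2,bz^2)$ meets $D$ with multiplicity $w(D)$. If $w(D)<2$ then $z\in\sJ(D_{|\Gamma})\subset\sJ(D)\Oh_\Gamma$, whereas $\sI_Z\Oh_\Gamma=(z^2)$. This proves (b). In (c), the equation contains none of the monomials $1,x,y,z,z^2$.
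\end{proof}

Counting conditions, and using $m^3L^3\ge125$, we get
\[
\vol(mL-3E)\ge m^3L^3-54>\tfrac9{16}m^3L^3 .
\]
For $k\gg0$, view $|k(mL-3E)|$ as a linear system on $X$. Write $kT$ for its fixed divisor, where $T=\sum\sigma_SS$, and $\fc$ for the base ideal of its mobile part. Let $k^2i_W$ be the local intersection number of two general mobile members on a slice of $W$. Finally, set
\[
d=L^2T,\qquad \wb=\min(w(T),3),\qquad R=td-\frac{d^2}\nu+\sum_W(LW)\,i_W .
\]

\begin{PROP}[Base locus inequality]\label{pro:base}
We can choose $k$ so that
\begin{equation}\label{eq:sharp}
r-\frac{r^2}{t(t\nu-d)}\le\frac{9(6-\wb)}{4t}+0.001\quad\text{for all $0\le r\le R$,}
\end{equation}
and moreover
\begin{align}
d&<1.2\quad\text{and}\quad R+0.66\,\wb\le3.96&&\text{if $L^3\ge2$,}\label{eq:lin2}\\
d&<0.75\quad\text{and}\quad R+0.53\,\wb\le3.18&&\text{if $L^3=1$.}\label{eq:lin1}
\end{align}
\end{PROP}

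\begin{proof}
On a log resolution $Y\to X'$ of the system, write $mL-3E=P+N$, with $kP$ free and $kN$ the fixed part. By Fujita's approximation theorem (\cite{La}, Theorem~11.4.11), we can take $P^3$ arbitrarily close to $\vol(mL-3E)$. The orthogonality estimate (\cite{BDPP}, Theorem~4.1) bounds $(P^2N)^2$ by a fixed multiple of $\vol(mL-3E)-P^3$; it is stated for ample $P$, and extends to nef and big $P$ by perturbation. So, given a small $\eta>0$, we can assume that
\[
P^3\ge\tfrac9{16}m^3L^3\quad\text{and}\quad P^2N\le\eta^2 .
\]

\subparagraph{Step 1}
Let $a_j$ be the coefficient of $E_j$ in $N$, and put $F=\frac12\sum_{a_j\le\eta}e_jE_j$. Since $N$ dominates the pullback of $a_jE_j$, we have $P^2E_j\le\eta$ for the omitted indices. By (\ref{eq:E2}),
\begin{align*}
P(P+F)^2&=mLP^2-P^2N-\sum_{a_j>\eta}e_jP^2E_j-\frac94\sum_{a_j\le\eta}\bigl(e_j+a_j-w_j(T)\bigr)\\
&\ge mLP^2-q,\qquad\text{where }q=\tfrac94(6-\wb)+12\eta .
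\end{align*}
Here we use that the last sum is at most $6-w(T)+2\eta$ if no index is omitted, and at most $3+\eta$ otherwise.

As $P$ is nef, the index theorem applies to the form $(D_1,D_2)\mapsto PD_1D_2$. Since $PLF=0$, it gives $L^2P\cdot P(P+F)^2\le(LP^2)^2$. In terms of $R'=mL^2P-LP^2$, we obtain
\begin{equation}\label{eq:hodge}
R'\cdot LP^2\le q\,L^2P,\quad\text{that is,}\quad R'-\frac{R'^2}{mL^2P}\le\frac qm .
\end{equation}

\subparagraph{Step 2}
Restricting to $\Sigma$ gives $L^2P=mL^3-d$ and $LP^2=L(mL-T)^2-\sum(LW)i_W$. Also $LT^2\le d^2/L^3$ by the index theorem. Therefore
\[
R'=md-LT^2+\sum(LW)\,i_W\ge R .
\]
Because $mL-P$ is effective, $P^3\le mLP^2\le m^2L^2P$. It follows that $LP^2\ge\frac9{16}mL^2P$ and $d\le\frac7{16}mL^3$. Hence $\frac9{16}md\le R'\le\frac{16}9\,q/m$, so that $d<43/t^2<t\nu$ for small $\eta$.

Moreover $R'<\frac12mL^2P$, so that $r-r^2/(mL^2P)$ is increasing on $[0,R']$. As $mL^2P\ge t(t\nu-d)$, (\ref{eq:hodge}) implies (\ref{eq:sharp}) for small $\eta$.

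\subparagraph{Step 3}
Suppose that $L^3\ge2$. Taking $r=4d-d^2/2$ in (\ref{eq:sharp}) gives $d(8-d)^2\le54.02$. Since $d<2.7$, this forces $d<1.2$, and so $t(t\nu-d)>27.2$. Now $r=3.96$ violates (\ref{eq:sharp}), so that $R<3.96$ and
\[
R\,(1-3.96/27.2)\le\tfrac9{16}(6-\wb)+0.001 .
\]
This gives $R\le0.66(6-\wb)$.

If $L^3=1$, we get in the same way $d(5-d)^2\le13.51$ and $d<1.72$, hence $d<0.75$. Then $R<3.18$ and $R\,(1-3.18/21.25)\le0.45(6-\wb)+0.001$, which gives $R\le0.53(6-\wb)$.
\end{proof}

We fix such a $k$ from now on. Let $V\subset X$ be the subscheme defined by the multiplier ideal $\sJ=\sJ(X,T;\fc^{1/k})$. The valuations $w_j$ have log discrepancy 3 in case (i) and 5 in case (ii), so that $\sJ\subset\sI_Z$. Since $P$ is nef and big, $H^1(\sJ(H))=0$. Thus
\begin{equation}\label{eq:nadel}
Z\subset V,\quad\text{and}\quad H^0(X,H)\to H^0(V,H)\text{ is onto.}
\end{equation}

\section{Surfaces singular along a curve}\label{sec:local}

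We recall some facts on a divisorial valuation $v$ centred at a smooth surface point $(\Sigma,p)$, normalised by $v(\fm)=1$ (see \cite{FJ}, Chaps.~3 and~6). Let $1=v_1\ge\dots\ge v_n$ be the values of the maximal ideals at the successive infinitely near centres of $v$. The log discrepancy of $v$ is $A=\sum v_i+v_n$, and its skewness is $\alpha=\sum v_i^2$. If a curve $f=0$ has multiplicities $\mu=\mu_1,\mu_2,\dots,\mu_n$ at these points, then
\begin{equation}\label{eq:val}
v(f)=\sum v_i\mu_i\le\mu\alpha,\qquad\text{and}\qquad A\ge1+\alpha .
\end{equation}

\begin{DEF}
A \emph{test of order $\ell\ge1$ along $W$} is such a valuation $v$ on a slice of $W$, together with a number $\Ah$ satisfying
\[
v(T)+v(\fc)/k\ge\Ah\ge A+\ell-1 .
\]
We write $\theta(D)=v(D)/\Ah$ for a $\Q$-divisor $D$ supported on $T$.
\end{DEF}

Tests arise as follows. Suppose that the components of $T$ through $W$ have coefficient $<1$, and that $h\in\fm^{\ell-1}$ does not lie in $\sJ\Oh_{\Sigma,p}$. By definition of the multiplier ideal, some divisorial valuation satisfies $v(T)+v(\fc)/k\ge A+v(h)$, and its centre must be $p$. We take $\Ah=A+v(h)$.

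\begin{LEM}\label{lem:theta}
Fix a test of order $\ell$ along $W\subset S$, and write $\mu=\mult_WS$, $\delta=\delta_W(S)$ and $\theta=\theta(S)$.
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item $\theta\le\mu$ and $2\ell(\theta-1)_+^2\le\delta$.
\item If $\ell=1$ then $\theta\le\mu(\delta+1)/(\mu+\delta)\le1+\delta/3$.
\item For small $\delta$, we have the following upper bounds for $\theta$:
\[
\begin{array}{c|ccc}
&\ell=1&\ell=2&\ell=3\\\hline
\delta=1&6/5&1&1\\
\delta=2&10/7&10/9&1
\end{array}
\]
If $\ell=2$ and $\delta\le4$ then $\theta\le5/3$.
\end{enumerate}
\end{LEM}

\begin{proof}
Let $f$ be the equation of $S$ on the slice. We have $2\delta\ge\sum\mu_i(\mu_i-1)$ and $v(f)-A\le\sum v_i(\mu_i-1)_+$. The last sum is at most $\delta$, and at most $\sqrt{2\alpha\delta}$ by Cauchy--Schwarz. Since $\Ah\ge\ell+\alpha\ge2\sqrt{\ell\alpha}$, this and (\ref{eq:val}) give (a), as well as
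\begin{equation}\label{eq:two}
v(f)\le\Ah+\delta+1-\ell\quad\text{and}\quad v(f)\le\mu(\Ah-\ell).
\end{equation}
For (b), add $\mu$ times the first inequality to $\delta$ times the second, and note that $\mu+\delta\ge\mu(\mu+1)/2\ge3(\mu-1)$.

In (c), the entries 1 come from (\ref{eq:two}). If $\delta\le2$ then $f$ is analytically $x^2+y^j$ with $j\le2\delta+1$. Its log canonical threshold is at least $5/6$ if $\delta=1$ and at least $7/10$ if $\delta=2$, and $\fm\subset\sJ(f^c)$ for $c<9/10$. This gives the other entries. Finally, $\delta\le4$ implies $\mu\le3$, so that for $\ell=2$ we get $3v(f)\le2(\Ah+3)+3(\Ah-2)=5\Ah$.
\end{proof}

The next lemma is a variant of inequalities of Corti \cite{Co} and of de Fernex, Ein and Musta\c t\u a \cite{dFEM}. Call a pair of positive numbers $(\kappa,\lambda)$ \emph{admissible} if $4(1-x)^2\ge\kappa-\lambda x$ for all real $x$; in particular $\kappa\le\lambda$. By computing discriminants, the following are admissible:
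\[
(\tfrac43,1.47),\quad(1.44,1.6),\quad(1.6,1.81),\quad(2,2.35),\quad(2.56,3.2),\quad(3.2,4.43).
\]

\begin{LEM}[Local intersection numbers]\label{lem:int}
Fix a test of order $\ell$ along $W$. Let $T_0$ and $T_1$ be the parts of $T$ formed by the components that are smooth, respectively singular, along $W$. Put $\sigma=\mult_WT_0$ and $\theta=\theta(T_1)$. Then
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item $i_W\ge4(1-\theta(T))_+^2$;
\item $i_W\ge4\ell(1-\theta)(1-\theta-\sigma)$ if $\theta+\sigma\le1$;
\item $i_W\ge\ell\bigl(\kappa(1-\sigma)-\lambda\theta\bigr)$ for every admissible pair.
\end{enumerate}
\end{LEM}

\begin{proof}
Two general mobile members have the same multiplicities $\mu_i$ at the centres of $v$, so $k^2i_W\ge\sum\mu_i^2\ge v(\fc)^2/\alpha$. Since $v(\fc)/k\ge\Ah(1-\theta(T))$, we get (a). If $\theta+\sigma\le1$ then by (\ref{eq:val})
\[
v(\fc)/k\ge\Ah(1-\theta)-\sigma\alpha\ge\ell(1-\theta)+\alpha(1-\theta-\sigma),
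\]
and (b) follows from $(x+y)^2\ge4xy$. The bound in (c) is $\le0$ if $\theta+\sigma\ge1$. Otherwise, the bounds in (b) and (c) are both linear in $\sigma$, and it is enough to compare them at $\sigma=0$ and at $\sigma=1-\theta$.
\end{proof}

From now on we assume that $L-K$ is nef.

\begin{LEM}[Genus bound]\label{lem:genus}
Let $g(S)=1+\frac12(K+S+L)LS$ be the sectional genus of $S$.
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item $\Delta(S)\le g(S)\le1+s+\frac12LS^2\le1+s+s^2/(2\nu)$.
\item Suppose that $s\le2$, $LW=1$ and $\delta=\delta_W(S)=g(S)>0$. Then $(\Sb,L)$ is a plane or a quadric, and $(K+S)W\le s-4+2\delta/s$, with equality if $s=1$.
\item If $L^3\ge2$ and $S\ne S'$ have degree 1, then $LSS'+\Delta(S)+\Delta(S')\le5$.
\end{enumerate}
\end{LEM}

\begin{proof}
On $\Sb$ we have $K+S=K_{\Sb}+G$, where the conductor $G$ has degree $LG=2\Delta(S)$. Hence $g(S)-\Delta(S)$ is the sectional genus of $(\Sb,L)$. The sectional genus of a normal polarised surface is a nonnegative integer, and it vanishes only for a surface of minimal degree with its hyperplane class (\cite{F2}, \S4, and \cite{F3}, \S5). The other inequalities in (a) follow from $KLS\le s$ and the index theorem.

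In (b), the sectional genus of $\Sb$ is 0, so $K_{\Sb}=(s-4)L$. The conductor lies over $W$, and $G^2\le(LG)^2/s$, with equality on $\proj^2$. Now use $(K+S)W=(K_{\Sb}+G)G/LG$.

For (c), combine $L(S+S')^2\le4/L^3\le2$ with $LS^2\ge2\Delta(S)-4$ and the same bound for $S'$.
\end{proof}

In particular, $\Delta(S)\le2$ if $s=1$, and $\Delta(S)\le(s+2)^2/4$ if $L^3\ge2$.

\section{Reduction to a curve}\label{sec:red}

To prove Theorem~\ref{th:main}, we assume for the rest of the paper that $H^0(X,H)\to\Oh_Z(H)$ is not onto, and look for a contradiction. We use the following part of the curve embedding theorem.

\begin{TEO}[\cite{CFHR}, Theorem~1.1]\label{th:cfhr}
Let $C$ be a projective Cohen--Macaulay curve, $H$ a Cartier divisor and $Z\subset C$ a finite subscheme with $H^0(C,H)\to\Oh_Z(H)$ not onto. Then some generically Gorenstein subcurve $B\subset C$ admits an inclusion $\sI_Z\Oh_B(H)\hookrightarrow\omega_B$ that does not extend to $\Oh_B(H)$.
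\end{TEO}

By Serre duality, $H^0(B,H)\to\Oh_{Z\cap B}(H)$ is then not onto. Comparing Euler characteristics gives $HB\le2p_aB-2+\length(Z\cap B)$.

\begin{PROP}\label{pro:curve}
We have $d<0.95$, and there is a generically Gorenstein curve $B$ with $Z\subset B\subset V$ and
\begin{equation}\label{eq:bad}
HB\le2p_aB .
\end{equation}
\end{PROP}

\begin{proof}
The surfaces contained in $V$ are the components of $T$ with coefficient $\ge1$. None of them meets $Z$: otherwise $d\ge1$ and $\wb\ge1$, so that $L^3\ge2$ by (\ref{eq:lin1}) and $R\ge3.5$, against (\ref{eq:lin2}).

Let $\mathcal F\subset\Oh_V$ be the largest subsheaf of finite length, and $C\subset V$ the subscheme that it defines. Since $H$ is free, (\ref{eq:nadel}) shows that the image of $H^0(V,H)$ in $\Oh_Z(H)$ is the line spanned by a nowhere vanishing section. This line contains no nonzero submodule, so $\mathcal F$ maps to zero in $\Oh_Z$. Hence $Z\subset C$.

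In particular, some curve $W\subset V$ meets $Z$. Take a test of order 1 along $W$, and put $x=\theta(T)$. Then $w(T)\ge x$ by Lemmas~\ref{lem:w} and~\ref{lem:theta}, and Lemma~\ref{lem:int} gives
\begin{equation}\label{eq:x}
i_W+0.66\,\wb\ge4(1-x)_+^2+0.66\min(x,3)\ge0.63 .
\end{equation}
If $L^3\ge2$, it follows from (\ref{eq:lin2}) that $4d-d^2/2\le3.33$, so that $d<0.95$. If $L^3=1$, we know this already.

Thus $V$ contains no surfaces, and $C$ is a Cohen--Macaulay curve. The map $H^0(V,H)\to H^0(C,H)$ is onto, so Theorem~\ref{th:cfhr} applies to $C$. The resulting curve $B$ contains $Z$, because $H$ is free.
\end{proof}

Write $B_Z\subset B$ for the largest subcurve all of whose components meet $Z$. It coincides with $B$ near $Z$, so $Z\subset B_Z$.

\begin{LEM}\label{lem:tests}
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item If $B$ has length at least $\ell$ at the generic point of $W$, and $\ell\le3$, then there is a test of order $\ell$ along $W$.
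\item If $B_Z$ is reduced then $d<0.76$.
\end{enumerate}
\end{LEM}

\begin{proof}
(a) On a slice, $B$ is defined by a Gorenstein ideal $I\supset\sJ\Oh_{\Sigma,p}$ of colength $\ge\ell$. Since $\fm^2$ has colength 3 and is not Gorenstein, there is an element $h\in\fm^{\ell-1}\setminus I$.

(b) We can assume that $L^3\ge2$. Choose a test of order 1 along each component of $B_Z$, and let $x$ be the least of the numbers $\theta(T)$. If $x>0$ then $T/x$ is not klt along any component of $B_Z$, so that $\sJ(T/x)\subset\sI_{B_Z}\subset\sI_Z$. Thus $w(T)\ge2x$. For the component attaining the minimum, the bound $0.63$ in (\ref{eq:x}) therefore improves to $1.21$. This gives $4d-d^2/2\le2.75$, and so $d<0.76$.
\end{proof}

\section{The degree of the curve}\label{sec:deg}

\begin{PROP}\label{pro:deg}
The curve $B$ has degree $LB=1$.
\end{PROP}

\subsection*{Preliminaries and plan of proof}

Assume that $LB\ge2$. In each case below we choose a list of tests, of orders $\ell_j$ along components $W_j$ of $B$, where a curve $W$ may be listed up to $LW$ times. To each test we attach an admissible pair $(\kappa_j,\lambda_j)$. For a component $S$ of $T$, define
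\[
\cost(S)=\sum_{\text{$S$ smooth along $W_j$}}\ell_j\kappa_j\ +\sum_{\text{$S$ singular along $W_j$}}\ell_j\lambda_j\theta_j(S)
\]
and $o(S)=\min(w(S),3)$. Since $\sum\sigma_S\le d<1$, we have $\wb\ge\sum\sigma_S\,o(S)$.

Let $\beta=0.66$ if $L^3\ge2$ and $\beta=0.53$ if $L^3=1$, and call $\cost(S)-\beta\,o(S)$ the \emph{net cost} of $S$. If every $S$ has net cost $\le bs$, then Lemma~\ref{lem:int}, (c) gives
\[
R+\beta\wb\ge\sum\ell_j\kappa_j+(t-b)d-d^2/\nu .
\]
By Propositions~\ref{pro:base} and~\ref{pro:curve} and Lemma~\ref{lem:tests}, (b), this is a contradiction in each of the following situations:
\[
\begin{array}{l|ccc}
&\sum\ell_j\kappa_j&b&\text{bound for $d$}\\\hline
L^3\ge2&4&3.55&0.95\\
L^3\ge2,\ B_Z\text{ reduced}&4&3.66&0.76\\
L^3=1&3.2&4.25&0.75
\end{array}
\]
So we need only bound the net cost of one surface at a time.

Write $\delta_j=\delta_{W_j}(S)$ and $\tb_j=\max(\theta_j(S),1)$. Then $\sum\delta_j\le\Delta(S)$. By Lemma~\ref{lem:theta}, (a) and Cauchy--Schwarz,
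\begin{equation}\label{eq:CS}
\cost(S)\le\sum\ell_j\lambda_j\tb_j\le\sum\ell_j\lambda_j+\Bigl(\tfrac12\Delta(S)\sum\ell_j\lambda_j^2\Bigr)^{1/2}.
\end{equation}
This takes care of large $s$. For small $s$ we use Lemma~\ref{lem:theta}, (b) and (c). The lower bounds for $o(S)$ come from Lemma~\ref{lem:w}. Cases 1--4 cover $L^3\ge2$.

\subsection*{Proof of Proposition~\ref{pro:deg}}

\paragraph{Case 1: $LB_Z\ge3$.}
Choose tests along components of $B_Z$ with $\sum\ell_j=3$, each with the pair $(\frac43,1.47)$. We check that $b=3.55$ works.

If $S$ is singular along no $W_j$, then either its cost is 0, or its net cost is at most $4-0.66$. Otherwise $o(S)\ge2$. If $s=1$, the table in Lemma~\ref{lem:theta} shows that the $j$th test contributes at most $\frac43\ell_j+0.431\,\delta_j$. The net cost is then at most $4.862-1.32<3.55$. If $s\ge2$, it is at most $4.41+0.91(s+2)-1.32<3.55s$ by (\ref{eq:CS}).

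\paragraph{Case 2: $B_Z$ is a double structure on a curve $W$ of degree 1.}
We use one test of order 2, with the pair $(2,2.35)$, and again $b=3.55$.

By Lemma~\ref{lem:genus}, (c), at most one component $S_0$ of degree 1 is singular along $W$, since two such would have $LSS'\ge4$. If $S_0$ exists, consider its conductor ideal $\mathfrak a\subset\Oh_X$. It contains the equation $f$ of $S_0$ and its partial derivatives, and on a slice every $h\in\mathfrak a$ satisfies $v(f)\le A+v(h)$.
\begin{itemize}
\item If $\mathfrak a\not\subset\sI_B$ at the generic point of $W$, we construct the test from some $h\in\mathfrak a\setminus\sI_B$. Then $\theta(S_0)\le1$, and $S_0$ has net cost at most $4.7-1.32<3.55$.
\item Otherwise $o(S_0)=3$, and for any test the net cost is at most $4.7\cdot\frac{10}9-1.98<3.55$.
\end{itemize}
A surface smooth along $W$ has net cost at most $4-0.66$. One of degree 2 that is singular along $W$ has net cost at most $4.7\cdot\frac53-1.32<7.1$. For $s\ge3$, (\ref{eq:CS}) gives
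\begin{equation}\label{eq:big}
\cost(S)\le4.7+1.175(s+2)<3.55s .
\end{equation}

\medskip
In the remaining cases with $L^3\ge2$, the curve $B_Z$ is reduced of degree $\le2$, and we take $b=3.66$. Choose two tests of order 1, so that every component of $B_Z$ occurs among $W_1,W_2$. If $S$ contains both curves then $Z\subset S$, so $o(S)\ge2$. If $S$ is singular along every component of $B_Z$ then $o(S)=3$.

Call $S$ \emph{special} if $s=1$, $o(S)=2$, $S$ contains both curves, and $\{\delta_1,\delta_2\}=\{0,2\}$.

\paragraph{Case 3: no component of $T$ is special.}
Use the pair $(2,2.35)$ for both tests. A surface of degree 1 containing only one of the curves costs at most $2.35\cdot\frac{10}7<3.66$. If it contains both, its net cost is bounded as follows:
\[
\begin{array}{c|cccc}
\{\delta_1,\delta_2\}&\{0,0\}&\{0,1\}&\{1,1\}&\{0,2\}\\\hline
\text{net cost}\le&4-1.32&4.82-1.32&5.64-1.98&5.36-1.98
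\end{array}
\]
Each entry is at most $3.66$. If $s=2$ then $\tb_j\le\frac73$ and $\tb_1+\tb_2\le\frac{10}3$. The net cost is at most $2.35\cdot\frac73$ if $S$ contains only one of the curves, and at most $2.35\cdot\frac{10}3-1.32$ if it contains both; these are less than $7.32$. For $s\ge3$, (\ref{eq:big}) holds as before.

\paragraph{Case 4: some component $S_0$ of $T$ is special.}
Number the curves so that $S_0$ is singular along $W_2$. Then $W_1$ meets $Z$, since otherwise $B_Z=W_2$ and $o(S_0)=3$. Use the pair $(2.56,3.2)$ for $W_1$ and $(1.44,1.6)$ for $W_2$.

The net cost of $S_0$ is at most $2.56+1.6\cdot\frac{10}7-1.32<3.66$. A surface not containing $W_1$ costs no more than in Case~3. So let $S\ne S_0$ contain $W_1$.
\begin{itemize}
\item Suppose that $s=1$. If $W_2\subset S$ then $LSS_0\ge3$, so $\Delta(S)=0$ by Lemma~\ref{lem:genus}, (c), and the net cost is at most $4-1.32$. If $W_2\not\subset S$, it is at most $2.56$ or $3.2\cdot\frac{10}7-1.32<3.66$, according as $S$ is smooth or singular along $W_1$.
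\item Suppose that $s=2$. If $W_2\not\subset S$, the net cost is at most $3.2\cdot\frac73-0.66<7.32$. If $W_2\subset S$ then $\cost(S)\le1.6(\tb_1+\frac{10}3)$. Now either $\tb_1\le2$ and $o(S)\ge2$, or $2<\tb_1\le\frac73$, in which case $\mult_{W_1}S\ge3$ and $o(S)=3$. Either way the net cost is less than $7.32$.
\item If $s\ge3$, the net cost is at most $4.8+1.27(s+2)-0.66<3.66s$ by (\ref{eq:CS}).
\end{itemize}

\paragraph{Case 5: $L^3=1$.}
Choose tests with $\sum\ell_j=2$ and $W_1$ meeting $Z$, each with the pair $(1.6,1.81)$, and take $b=4.25$. If $s=1$ then $\sum\ell_j\tb_j\le\frac{17}7$. The net cost is at most $1.81\cdot\frac{17}7-0.53$ if $W_1\subset S$, and at most $1.81\cdot\frac{10}7$ otherwise; both are less than $4.25$. If $s\ge2$ then $\Delta(S)\le\frac54s^2$, and (\ref{eq:CS}) gives $\cost(S)\le3.62+2.03s<4.25s$. \qed

\section{Curves of degree 1}\label{sec:one}

We now know that $B=W$ is an integral curve containing $Z$, with $LW=1$ and $KW\le1$. It remains to contradict (\ref{eq:bad}). Let $\Wt$ be the normalisation of $W$, let $c$ be the degree of the conductor on $\Wt$, and set
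\[
n=2g(\Wt)+c .
\]

\begin{LEM}\label{lem:pa}
If $n\le1$ then $p_aW=0$; if $n=2$ then $p_aW\le1$; and if $n\le4$ then $p_aW\le2$.
\end{LEM}

\begin{proof}
If $c=0$ then $p_aW=n/2$. Otherwise $c\ge2$ and $p_aW\le g(\Wt)+c-1$, with equality only if the conductor is the ideal $\fm_x$ of a point. This proves everything unless $g(\Wt)=0$, $c=4$ and equality holds. But then $\fm_x$ is an ideal of colength 4 in $\Oh_{\Wt}$, so $\dim\fm_x/\fm_x^2=4$, which is impossible in a smooth threefold.
\end{proof}

The next lemma is a form of subadjunction. It is proved in the appendix to this section.

\begin{LEM}[Conductor bound]\label{lem:sub}
Let $S$ be a surface containing $W$.
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item If $S$ is singular along $W$, with log canonical threshold $\gamma$ at the generic point of $W$, then $n-2\le(K+\gamma S)W$.
\item If $S$ is smooth along $W$ then $n-2\le(K+S)W+1$.
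\end{enumerate}
\end{LEM}

Fix a test of order 1 along $W$.

\begin{LEM}\label{lem:exc}
Some component $S$ of $T$ is singular along $W$ and satisfies $\theta(S)>\frac34s$ if $L^3\ge2$, respectively $\theta(S)>\frac65s$ if $L^3=1$.
\end{LEM}

\begin{proof}
Suppose not, and take $\sigma$ and $\theta=\theta(T_1)$ as in Lemma~\ref{lem:int}. Then $\sigma+\theta\le d<1$ if $L^3\ge2$, and $\sigma+\theta\le\frac65d<1$ if $L^3=1$. Since $Z\subset W$, we can apply Lemma~\ref{lem:w}, (b) to the components of $T_0$, and to $T_1/\theta$ if $\theta>0$. This gives $\wb\ge2\sigma+2\theta$.

If $L^3=1$ then $d\ge\sigma+\frac56\theta$. The pair $(3.2,4.43)$ gives
\[
R+0.53\,\wb\ge4.25d+3.2-3.2\sigma-3.37\theta\ge3.2,
\]
which contradicts (\ref{eq:lin1}).

If $L^3\ge2$, we need the sharper inequality (\ref{eq:sharp}). Write $d=\sigma+\frac43\theta+y$ with $y\ge0$, and put
\[
r=4d-\tfrac12d^2+4(1-\theta)(1-\theta-\sigma),\qquad x=4-r .
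\]
Then $0\le r\le R<4$. Since $\frac12d^2\le\frac89\theta^2+\sigma+y$, we have
\[
0<x=\tfrac83\theta-4\theta^2-4\sigma\theta-4y+\tfrac12d^2\le\tfrac83\theta-\tfrac{28}9\theta^2+\sigma-3y<1.6 .
\]
Also $r^2/(32-4d)\le r^2/32+d/14$. So (\ref{eq:sharp}) implies that
\[
\tfrac18+\tfrac98(\sigma+\theta)\le\tfrac34x+\tfrac1{32}x^2+\tfrac1{14}d+0.001\le\tfrac45x+\tfrac1{14}d+0.001 .
\]
Substitute for $x$ and $d$, and move the terms in $\sigma$ and $\theta$ to the right. Then $\sigma$ and $y$ have negative coefficients, and we are left with
\[
\tfrac18\le1.104\,\theta-2.488\,\theta^2+0.001<0.124,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $S$ as in Lemma~\ref{lem:exc}, and write $\delta=\delta_W(S)$. Its log canonical threshold along $W$ satisfies $\gamma\le1/\theta(S)$. We note two consequences of Lemma~\ref{lem:theta}: we have $\theta(S)\le1+\sqrt{\delta/2}$; and if $\delta\le5$ then $\mult_WS\le3$, so that $\theta(S)\le\frac94$. In each of the following cases we show that $HW=m+KW>2p_aW$, contrary to (\ref{eq:bad}).

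\paragraph{Case $L^3=1$.}
If $s=2$ then $\delta\le5$, and if $s\ge3$ then $\delta\le\frac54s^2$. Both contradict $\theta(S)>\frac65s$, as does $s=\delta=1$. Hence $s=1$ and $\delta=g(S)=2$.

By Lemma~\ref{lem:genus}, (b), we have $\Sb=\proj^2$ and $(K+S)W=1$. On $\proj^2$ the class of $S$ is a multiple of $L$, so $SW=LS^2\le1$. Together with $KW\le1$, this shows that both $KW$ and $SW$ lie in $\{0,1\}$. Now Lemma~\ref{lem:sub} gives $n\le3$, so that $2p_aW\le4<5\le HW$.

\paragraph{Case $L^3\ge2$, $(L-K)LS=0$ and $LS^2\ge0$.}
The nef divisor $L-K$ has degree 0 on $S$, so it is numerically trivial there by the index theorem. Thus $KW=1$ and $HW\ge5$, and it is enough to prove that $n\le4$. If $SW\le\frac32s$ then $\gamma SW<2$, and this follows from Lemma~\ref{lem:sub}, (a).

Otherwise, choose a rational number $x$ with $1/SW<x<2/(3s)$. For $0\le j\le xa$, the divisor $aL-jS$ has degree at most $as$ on $S$. Filtering its sections by their order of vanishing along a general curve in a multiple of $|L|$, we get $h^0(S,aL-jS)\le\frac12a^2s+O(a)$, uniformly in $j$. Summing over $j$ gives
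\[
\vol(L-xS)\ge L^3-3xs>0 .
\]
But $(L-xS)W<0$, so there is a surface $S'\supset W$ with $S'W<0$. Whichever part of Lemma~\ref{lem:sub} applies to $S'$ gives $n-2\le KW=1$.

\paragraph{The remaining case.}
Here $L^3\ge2$ and $LS^2-(L-K)LS\le\lfloor s^2/2\rfloor-1$. Therefore
\[
\delta\le g(S)\le1,\ 3,\ 5,\ 8\quad\text{for $s=1,2,3,4$ respectively.}
\]
The condition $\theta(S)>\frac34s$ now rules out $s=3$ and $s=4$. It also rules out $s\ge5$, where $\theta(S)\le1+(s+2)/\sqrt8<\frac34s$. If $s=2$, it forces $\delta=3$. So $(s,\delta)=(1,1)$ or $(2,3)$, and $\delta=g(S)$. We combine Lemma~\ref{lem:genus}, (b) with the inequality
\[
n-2\le(1-\gamma)KW+\gamma(K+S)W .
\]
If $s=1$ then $(K+S)W=-1$ and $\gamma\ge\frac56$, so that $n\le1$. If $s=2$ then $(K+S)W\le1$ and $\gamma<\frac23$, so that
\[
n\le3\ \text{ if $KW=1$},\qquad n\le2\ \text{ if $KW=0$ or $-1$},\qquad n\le1\ \text{ if $KW\le-2$}.
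\]
By Lemma~\ref{lem:pa}, either $2p_aW<4+KW\le HW$, or $p_aW=0$. In the latter case we need only that $HW>0$. This holds because $K+3L$ is nef unless $(X,L)=(\proj^3,\Oh(1))$ (\cite{F1}, Theorem~1), so that $H$ is ample.

Thus $|H|$ separates every subscheme of length 2, and $H$ is very ample.
\end{proof}

\subsection*{Appendix: Proof of Lemma~\ref{lem:sub}}

Both parts use the same observation: a nonzero ideal of $\Oh_W$ that is also an $\Oh_{\Wt}$-module lies in the conductor, so it has degree $\le-c$ on $\Wt$.

\paragraph{Proof of (a).}
We follow the method of \cite{Ka}. At its generic point, $W$ is a minimal log canonical centre of $(X,\gamma S)$. By tie breaking (\cite{Ko2}, Proposition~8.7.1), there is an effective $\Q$-divisor $D$, with $DW$ arbitrarily close to $\gamma SW$, which is log canonical at the generic point of $W$, has a single log canonical place $G$ there, and such that $G$ has centre $W$. It is enough to prove that $n-2\le(K+D)W$.

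On a log resolution $f\colon Y\to X$, write
\[
K_Y+G+\Theta=f^*(K+D)+F,
\]
where $F$ is integral, $\Theta$ has coefficients in $[0,1)$, and neither contains $G$. The positive part of $F$ is exceptional, and $F$ is effective over the generic point of $W$. So $f_*\Oh_Y(F)$ is an ideal sheaf, trivial at that point, and $f_*\Oh_Y(F-G)$ is its intersection with $\sI_W$.

By Kawamata--Viehweg vanishing, $R^1f_*\Oh_Y(F-G)=0$. Hence $\mathcal M=f_*\Oh_G(F)$ is a nonzero ideal of $\Oh_W$. It is an $\Oh_{\Wt}$-module, because $G\to W$ factors through a morphism $\varphi\colon G\to\Wt$. Therefore the line bundle $\mathcal N=\omega_{\Wt}\otimes\mathcal M^{-1}$ has degree at least $n-2$.

If $\deg\mathcal N>(K+D)W$, then $F_{|G}+\varphi^*\mathcal N$ is numerically $K_G+\Theta_{|G}$ plus the pullback of an ample $\Q$-divisor. Koll\'ar's vanishing theorem (\cite{Ko1}, Theorem~10.19) then says that its direct image $\mathcal M\otimes\mathcal N=\omega_{\Wt}$ has $H^1=0$, which is false. \qed

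\paragraph{Proof of (b).}
Let $f\colon\widetilde S\to S$ be a log resolution of $(S,W)$, and $\Gamma\cong\Wt$ the birational transform of $W$. Let $\Gamma^*=\Gamma+\Theta$ be its numerical pullback; that is, $\Theta$ is the effective $\Q$-divisor supported on the contracted curves for which $\Gamma^*$ has degree 0 on each of them. By the index theorem, $(\Gamma^*)^2\le(LW)^2/s\le1$.

Put $F=K_{\widetilde S}-\lfloor\Theta\rfloor$. Then $f_*\Oh(F)\subset\omega_S$, with equality at the generic point of $W$. Also $R^1f_*\Oh(F-\Gamma)=0$ by Kawamata--Viehweg vanishing, since $F-\Gamma=K_{\widetilde S}+\lceil-\Gamma^*\rceil$. As in (a), $f_*\Oh_\Gamma(F)$ is therefore an $\Oh_{\Wt}$-module contained in $\Oh_W(K+S)$, and
\[
(K+S)W-c\ \ge\ F\Gamma\ \ge\ 2g(\Wt)-2-(\Gamma^*)^2\ \ge\ 2g(\Wt)-3 .
\]
This is the required inequality. \qed

\begin{thebibliography}{BBMT}

\bibitem[BBMT]{BBMT} A. Bayer, A. Bertram, E. Macr\`\i\ and Y. Toda, Bridgeland stability conditions on threefolds II: an application to Fujita's conjecture, J. Algebraic Geom. 23 (2014), 693--710.

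\bibitem[Bo]{Bo} E. Bombieri, Canonical models of surfaces of general type, Publ. Math. IHES 42 (1973), 171--219.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem[CFHR]{CFHR} F. Catanese, M. Franciosi, K. Hulek and M. Reid, Embeddings of curves and surfaces, Nagoya Math. J. 154 (1999), 185--220.

\bibitem[CCZ]{CCZ} J. A. Chen, M. Chen and D.-Q. Zhang, The 5-canonical system on 3-folds of general type, J. Reine Angew. Math. 603 (2007), 165--181.

\bibitem[Co]{Co} A. Corti, Singularities of linear systems and 3-fold birational geometry, in Explicit birational geometry of 3-folds, Cambridge Univ. Press, 2000, 259--312.

\bibitem[dFEM]{dFEM} T. de Fernex, L. Ein and M. Musta\c t\u a, Multiplicities and log canonical threshold, J. Algebraic Geom. 13 (2004), 603--615.

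\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, Global generation of pluricanonical and adjoint linear series on smooth projective threefolds, J. Amer. Math. Soc. 6 (1993), 875--903.

\bibitem[FJ]{FJ} C. Favre and M. Jonsson, The valuative tree, Lecture Notes in Math. 1853, Springer, 2004.

\bibitem[F1]{F1} T. Fujita, On polarized manifolds whose adjoint bundles are not semipositive, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987), 167--178.

\bibitem[F2]{F2} T. Fujita, Remarks on quasi-polarized varieties, Nagoya Math. J. 115 (1989), 105--123.

\bibitem[F3]{F3} T. Fujita, Classification theories of polarized varieties, Cambridge Univ. Press, 1990.

\bibitem[F4]{F4} T. Fujita, Towards a separation theorem of points by adjoint linear systems on polarized threefolds, arXiv:alg-geom/9411001.

\bibitem[GP]{GP} F. J. Gallego and B. P. Purnaprajna, Very ampleness and higher syzygies for Calabi--Yau threefolds, Math. Ann. 312 (1998), 133--149.

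\bibitem[Ka]{Ka} Y. Kawamata, On Fujita's freeness conjecture for 3-folds and 4-folds, Math. Ann. 308 (1997), 491--505.

\bibitem[Ko1]{Ko1} J. Koll\'ar, Shafarevich maps and automorphic forms, Princeton Univ. Press, 1995.

\bibitem[Ko2]{Ko2} J. Koll\'ar, Kodaira's canonical bundle formula and adjunction, in Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem[La]{La} R. Lazarsfeld, Positivity in algebraic geometry II, Springer, 2004.

\bibitem[Le]{Le} S. Lee, Remarks on the pluricanonical and the adjoint linear series on projective threefolds, Comm. Algebra 27 (1999), 4459--4476.

\bibitem[OP]{OP} K. Oguiso and T. Peternell, On polarized canonical Calabi--Yau threefolds, Math. Ann. 301 (1995), 237--248.

\bibitem[Op]{Op} OpenAI, Fujita's freeness conjecture, preprint, September 2026, github.com/openai/math.

\bibitem[Re]{Re} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988), 309--316.

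\bibitem[Sa]{Sa} F. Sakai, Reider--Serrano's method on normal surfaces, in Algebraic geometry (L'Aquila, 1988), Lecture Notes in Math. 1417, Springer, 1990, 301--319.

\bibitem[Sch]{Sch} B. Schmidt, Counterexample to the generalized Bogomolov--Gieseker inequality for threefolds, Int. Math. Res. Not. (2017), 2562--2566.

\end{thebibliography}
\end{document}
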